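\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Stratified $\beta$-numbers and universal traveling salesman tours}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75, 53C17, 90C27}
\keywords{Traveling Salesman Theorem, universal TSP, Jones $\beta$ numbers, Carnot groups}

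\begin{abstract}
A universal traveling salesman tour of a finite metric space is one linear order that is used to visit every subset. We show that the analyst's traveling salesman theorem governs how efficient such a tour can be. For $n$-point subsets of any Carnot group other than $\R$, and in particular of the Euclidean plane, the best worst-case competitive ratio of a random order is comparable to $\sqrt{\log n}$. We also construct deterministic orders with ratio $(\log n)^{2/3+o(1)}$ in the plane and in the first Heisenberg group, and with ratio a power of $\log n$ less than one in every Carnot group. The previous upper bound for the planar grid was $\log n/\log\log n$. Our upper bounds rest on S.~Li's estimate for stratified $\beta$-numbers.
\end{abstract}

\maketitle

\section{Introduction}

The universal traveling salesman problem asks for a linear order on a metric space such that every finite subset, visited in that order, is traversed almost as efficiently as possible. Given an order $\prec$ and a set $S=\{x_1\prec\dots\prec x_m\}$, define
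\[
\cost_\prec(S):=\sum_{i=1}^{m-1}d(x_i,x_{i+1}),
\]
and let $\opt(S)$ be the least cost of $S$ over all orders. Using closed tours instead would change both quantities by at most a factor of 2. For a finite metric space $\Omega$, the deterministic and randomized \emph{competitive ratios} are
\[
R(\Omega):=\min_{\prec}\max_{S\subset\Omega}\frac{\cost_\prec(S)}{\opt(S)},\qquad
R^*(\Omega):=\min_{\text{random}\prec}\ \max_{S\subset\Omega}\frac{\E\cost_\prec(S)}{\opt(S)}.
\]
Here $S$ has at least two points, and the second minimum is over probability distributions on orders. For an infinite space $G$, we let $R_G(n)$ and $R_G^*(n)$ be the suprema of these ratios over subsets $\Omega\subset G$ with at most $n$ points. Clearly $R_G^*\le R_G$.

The problem goes back to Platzman and Bartholdi \cite{PB}, who ordered the square along a space-filling curve and proved that $R_{\R^2}(n)\lesssim\log n$. Bertsimas and Grigni \cite{BG} showed that this order does lose a logarithm, and they conjectured that every order of the planar grid does. A logarithmic upper bound holds in all doubling spaces \cite{JLNRS}, and for random orders in all metric spaces \cite{SS}. There are metric spaces in which even random orders lose a logarithm \cite{GKSS}. In the plane, the conjecture was disproved by Christodoulou and Sgouritsa.

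\begin{theorem}[\cite{CS}]
If $\Omega$ is the $n\times n$ grid, then $R(\Omega)\lesssim\log n/\log\log n$.
\end{theorem}

In the other direction, Hajiaghayi, Kleinberg and Leighton \cite{HKL} proved the lower bound $(\log n/\log\log n)^{1/6}$ for the grid. For orders of the square, Kravaris \cite{Kr} raised the exponent to $1/2$. These are the best planar bounds we know of. They leave open the power of $\log n$, and even whether it is less than one.

The \emph{analyst's} traveling salesman problem has developed separately. Jones \cite{Jones} characterized the subsets of rectifiable curves in $\R^2$ by a square sum of $\beta$-numbers, and Okikiolu \cite{Ok} did so in $\R^q$. After partial results in Carnot groups (see \cite{CLZ} and its references), Li found the right coefficients there. In a Carnot group of step $s$, let $\pi_i$ be the quotient map onto the first $i$ layers. The \emph{stratified $\beta$-numbers} of a set $E$ are given by
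\[
\hat\beta_E(x,r)^{2s}:=\inf_L\sum_{i=1}^s\sup_{z\in E\cap B(x,r)}\left(\frac{d(\pi_i(z),\pi_i(L))}{r}\right)^{2i},
\]
where $L$ ranges over horizontal lines. We will use the necessary direction of Li's characterization.

\begin{theorem}[{\cite[Theorem 1.5]{Li}}]\label{th:li}
Let $G$ be a Carnot group of step $s$ and Hausdorff dimension $Q$. There is a constant $C$ such that every curve $\Gamma\subset G$ of length $\ell$ satisfies
\[
\int_0^\infty\int_G\hat\beta_\Gamma(x,r)^{2s}\,dx\,\frac{dr}{r^Q}\le C\ell.
\]
\end{theorem}

We show that this inequality determines the randomized competitive ratio. The \emph{rank} of a Carnot group is the dimension of its first layer. The only group of rank one is $\R$, where the usual order is optimal for every subset.

\begin{theorem}\label{th:random}
Let $G$ be a Carnot group of rank at least 2, for instance $\R^q$ with $q\ge2$. There is a constant $C>1$ depending only on $G$ so that for all $n\ge2$,
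\[
C^{-1}\sqrt{\log n}\le R_G^*(n)\le C\sqrt{\log n}.
\]
\end{theorem}

For deterministic orders we also save a power of the logarithm.

\begin{theorem}\label{th:det}
Let $G$ be a Carnot group of rank $q\ge2$. There is a constant $C>1$ depending only on $G$ so that for all $n\ge3$,
\[
C^{-1}\sqrt{\log n}\le R_G(n)\le C(\log n)^{1-\frac1{4q-5}}\,e^{C\sqrt{\log\log n}}.
\]
In particular, $R_G(n)\le(\log n)^{2/3+o(1)}$ in the plane and in the first Heisenberg group.
\end{theorem}

In both theorems the upper bound holds for finite $\Omega$ of any size, provided only subsets $S$ with at most $n$ points are tested. The lower bound holds for nets of a ball, and so for the planar grid. It removes the $\log\log n$ from the bound of \cite{Kr}, and it applies to random orders.

Two questions are not settled here. We do not know the sharp exponent in Theorem \ref{th:det}. Also, our orders depend on $n$, so we do not decide whether each fixed order of the whole square loses a logarithm, with a constant depending on the order.

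We now describe the proofs. Like those of \cite{CS}, our orders are relatives of Lebesgue's space-filling curve. We cut space into cells by level sets of functions whose gradients all lie within a small angle $\theta$ of one horizontal direction $k$. The resulting order is monotone along every horizontal line that is not nearly orthogonal to $k$. Let $\Gamma$ be the optimal path through $S$. The order can waste length in a ball only if $\Gamma$ is nearly orthogonal to $k$ there, or is not flat. For random $k$, the first alternative has probability about $\theta$ at each of $\log n$ scales, and Theorem \ref{th:li} bounds the cost of the second by $\opt(S)/\theta$. The two losses balance at $\theta=(\log n)^{-1/2}$. For the deterministic bound, $k$ rotates slowly with the scale, and a curve can follow the rotation only by bending.

The stratification matters here. We need the distance to a line in the first layer to be \emph{square} summable, while the higher layers are only compared with a threshold. The unstratified estimate of \cite{CLZ} has a larger exponent and does not give this.

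Section \ref{s:lower} proves the lower bounds. Section \ref{s:skew} constructs the orders, and Sections \ref{s:random} and \ref{s:det} prove the two upper bounds.

\section{Preliminaries}

Throughout, $G$ is a Carnot group of step $s$, rank $q\ge2$, topological dimension $M$ and Hausdorff dimension $Q$, with dilations $\delta_\lambda$. We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $G$. Balls are closed.

We identify the first layer with Euclidean $\R^q$ and let $d$ be the Carnot--Carath\'eodory metric, which is geodesic and doubling. All homogeneous metrics are biLipschitz equivalent, so this choice affects only constants. The projection $\pi=\pi_1:G\to\R^q$ is a 1-Lipschitz homomorphism. It maps a horizontal line $g\exp(\R v)$, where $|v|=1$, isometrically onto an affine line with direction $v$. Lebesgue measure is invariant under left and right translations, and balls of radius $r$ have measure proportional to $r^Q$.

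In exponential coordinates, $|x-y|\lesssim d(x,y)\lesssim|x-y|^{1/s}$ on the unit ball. Translating, dilating and multiplying by a constant, we get for every $g\in G$ and $\rho>0$ a map $\psi_{g,\rho}:B(g,\rho)\to\R^M$ such that
\begin{equation}\label{e:chart}
c_1\rho\left(\frac{d(x,y)}{\rho}\right)^s\le\|\psi_{g,\rho}(x)-\psi_{g,\rho}(y)\|_\infty\le d(x,y),
\end{equation}
where $c_1\in(0,1)$ depends only on $G$.

Fix a curve $\Gamma$ of length $\ell$. For a ball $B=B(z,r)$ meeting $\Gamma$, let $b_B$ be the least $b\ge0$ for which some horizontal line $L$ satisfies
\begin{equation}\label{e:b}
\operatorname{dist}(\pi(x),\pi(L))\le br,\qquad d(x,L)\le b^{1/s}r,\qquad\forall x\in\Gamma\cap B.
\end{equation}
The minimum exists by compactness, and we let $v_B$ be the direction of a minimizing line. Note that $b_B\le2$ and $b_B^2\le\hat\beta_\Gamma(z,r)^{2s}$. If $B'\subset B$ meets $\Gamma$ and has radius $r'\le r$, then using the same line gives
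\begin{equation}\label{e:mono}
b_{B'}\le(r/r')^sb_B.
\end{equation}

We will use Theorem \ref{th:li} in the following discrete form.

\begin{lemma}\label{l:li}
For $j\in\Z$, let $X_j\subset\Gamma$ be $2^{-j}$-separated. Then $\#X_j\lesssim1+2^j\ell$ and
\[
\sum_j\sum_{z\in X_j}b_{B(z,10\cdot2^{-j})}^2\,2^{-j}\lesssim\ell.
\]
\end{lemma}

\begin{proof}
The first bound follows by cutting $\Gamma$ into arcs of length less than $2^{-j}$. For the second, let $d(x,z)<2^{-j-1}$ and $2^{4-j}\le r<2^{5-j}$. Then \eqref{e:mono} gives $b_{B(z,10\cdot2^{-j})}^2\lesssim\hat\beta_\Gamma(x,r)^{2s}$. These regions of pairs $(x,r)$ are disjoint for different $(j,z)$, and each has measure comparable to $2^{-j}$ with respect to $r^{-Q}dx\,dr$. Now apply Theorem \ref{th:li}.
\end{proof}

The next lemma says that $v_B$ determines the direction of every long chord of $\Gamma\cap B$.

\begin{lemma}\label{l:dir}
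Let $B$ have radius $r$, let $x,y\in\Gamma\cap B$, and put $\Delta=\pi(y)-\pi(x)$.
\begin{enumerate}[label=(\arabic*)]
\item We have $\Delta=tv_B+w$ with $|t|\le2r$ and $|w|\le2b_Br$.
\item If $d(x,y)\ge\tau r$ and $b_B\le(\tau/10)^s$ for some $\tau\in(0,1]$, then $|\Delta|\ge d(x,y)/2$, and $\Delta/|\Delta|$ is within $8b_B/\tau$ of $v_B$ or of $-v_B$.
\item If $B'\subset B$ is centered on $\Gamma$ and has radius $r'=r/\Lambda$, where $\Lambda\ge1$ and $r'\le10\diam\Gamma$, then $\min_\pm|v_{B'}\pm v_B|\lesssim\Lambda^sb_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), decompose $\Delta$ orthogonally and use \eqref{e:b}. For (2), move $x$ and $y$ to their nearest points on $L$, where $\pi$ is an isometry. This gives $|\Delta|\ge d(x,y)-4b_B^{1/s}r\ge d(x,y)/2$. By (1), the angle between $\Delta$ and $v_B$ has sine at most $4b_B/\tau$.

Claim (3) is trivial if $b_B>(200\Lambda)^{-s}$. Otherwise, as $\Gamma$ is connected, it has a point at distance $r'/20$ from the center of $B'$. Apply (2) to this point and the center, once in $B$ with $\tau=1/(20\Lambda)$ and once in $B'$ with $\tau=1/20$, using \eqref{e:mono}.
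\end{proof}

Finally, given an order and a finite set $S$, a \emph{jump} is a pair $e=(x,y)$ of consecutive points $x\prec y$ of $S$. We write $|e|=d(x,y)$ and $\Delta_e=\pi(y)-\pi(x)$, so that $\cost_\prec(S)=\sum_e|e|$.

\section{A lower bound for all orders}\label{s:lower}

In this section we construct a random set on which every order is inefficient. As in \cite{HKL,Kr}, we find at every scale many points that precede their neighbors on both sides. Instead of perturbing a line, we use a Koch curve with small angles, and we locate these points by a parity argument.

\begin{proposition}\label{p:lower}
There are constants $c,R_0>0$ depending only on $G$ so that the following holds for all large $N$. Let $\eta=4^{-N}/100$, and let $\Omega$ be a finite set such that every point of $B(0,R_0)$ is within $\eta$ of $\Omega$. Then there is a random set $S\subset\Omega$ of $4^N$ points such that $\opt(S)\lesssim1$ always, and $\E\cost_\prec(S)\ge c\sqrt N$ for every order $\prec$ of $\Omega$.
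\end{proposition}

This implies the lower bounds in Theorems \ref{th:random} and \ref{th:det}. Indeed, averaging over a random order shows that $R^*(\Omega)\gtrsim\sqrt N$. We can take $\#\Omega\lesssim4^{QN}$, and hence $N$ comparable to $\log n$.

\subsection{Random Koch curves}
Identify a plane in the first layer with $\C$. Let $m$ be an odd integer with $\sqrt N\le m\le\sqrt N+2$, and put
\[
\sigma=\pi/m,\qquad\zeta=e^{i\sigma},\qquad\alpha=(2+2\cos\sigma)^{-1},\qquad r_j=\alpha^j,
\]
where $\pi$ in this line is the number. We \emph{refine} an edge vector $u\in\C$ by replacing it with the four consecutive edges
\[
\alpha u,\quad\alpha\omega u,\quad\alpha\bar\omega u,\quad\alpha u,
\]
where $\omega\in\{\zeta,\bar\zeta\}$ is chosen by a fair coin. These edges sum to $u$. Traversed backwards, they have the law of a refinement of $-u$.

Start with a uniformly random unit vector, and refine all edges independently $N$ times. This gives polygons $\gamma_0,\dots,\gamma_N:[0,1]\to\C$, where $\gamma_j$ has $4^j$ edges of length $r_j$, each parameterized linearly by an interval of length $4^{-j}$. For large $N$ we have $1/4\le\alpha\le1/3$. The length of $\gamma_N$ is $(4\alpha)^N=\cos(\sigma/2)^{-2N}$, which is at most an absolute constant $\ell_0$.

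\begin{lemma}\label{l:koch}
If $N$ is large, $1\le j\le N$ and $4^{-j}\le t'-t<1$, then $|\gamma_N(t')-\gamma_N(t)|\ge r_j/2$.
\end{lemma}

\begin{proof}
Decreasing $j$, we may assume $t'-t<4^{1-j}$. Refinement preserves the angles at old vertices, so consecutive edges of $\gamma_j$ make an angle of at most $2\sigma$. The interval $[t,t']$ meets at most five edges of $\gamma_j$. Thus $|\gamma_j(t')-\gamma_j(t)|\ge r_j\cos8\sigma$. Also $\|\gamma_{i+1}-\gamma_i\|_\infty\lesssim\sigma r_i$ for each $i$, so $\|\gamma_N-\gamma_j\|_\infty\lesssim\sigma r_j$.
\end{proof}

Choose $g$ uniformly in $B(0,2\ell_0)$, independently of $\gamma_N$, and lift $\gamma_N$ to a horizontal curve in $G$ starting at $g$. The lift has length at most $\ell_0$, and we take $R_0=3\ell_0$. Replace the midpoint of each of its $4^N$ edges by a nearest point of $\Omega$, breaking ties by a fixed enumeration, and call the resulting set $S$. Since $\pi$ is 1-Lipschitz, Lemma \ref{l:koch} shows that these points are distinct. Visiting them along the curve gives $\opt(S)\le\ell_0+2\cdot4^N\eta\lesssim1$.

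\subsection{Signs}
Fix an order of $\Omega$ and a level $1\le j<N$. The part of the lifted curve that comes from an edge $u$ of $\gamma_j$ is a \emph{piece with chord $u$}. It is determined by its starting point and the $N-j$ rounds of refinement of $u$. Give a piece the sign $+$ if the earliest of its points of $\Omega$ comes from its first half, and the sign $-$ otherwise. This makes sense for a piece starting at any point of $B(0,\ell_0)$, whether or not it belongs to our curve. Reversing a piece changes its sign.

\begin{lemma}\label{l:signs}
Let $Z_j$ be the number of pairs of adjacent pieces of level $j$ with different signs. Then $\E Z_j\gtrsim4^j/m$.
\end{lemma}

\begin{proof}
For $x\in B(0,\ell_0)$ and $|u|=r_j$, take two independent random pieces starting at $x$, with chords $u$ and $-\zeta u$. Let $\phi(x,u)$ be the probability that they have the same sign. Since $m$ is odd, $(-\zeta)^m=1$. Now take independent pieces starting at $x$ with chords $(-\zeta)^lu$ for $l\in\Z/m\Z$. In an odd cycle, two consecutive signs must agree. Hence $\sum_l\phi(x,(-\zeta)^lu)\ge1$. The average of $\phi(x,u)$ over $u$ is therefore at least $1/m$, for every $x$.

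Consider one of the $4^{j-1}$ edges of $\gamma_{j-1}$, and the first two pieces into which it is refined. Call their chords $-u$ and $-\omega u$. The direction of $u$ is uniform, and independently $\omega=\zeta$ with probability $1/2$. Given $\gamma_j$, the two pieces are refined independently.

The common endpoint of these pieces is $x=gh$, where $h\in B(0,\ell_0)$ depends only on $\gamma_N$. Given $\gamma_N$, the point $x$ is thus uniform on $B(0,2\ell_0)h$, which contains $B(0,\ell_0)$. So the joint law of $(x,\gamma_N)$ is at least $2^{-Q}$ times the product of the uniform measure on $B(0,\ell_0)$ and the law of $\gamma_N$. When reversed, the first piece starts at $x$ and has the law of a piece with chord $u$. The two pieces have different signs exactly when the reversed first piece and the second piece have the same sign. This has probability at least $2^{-Q-1}/m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
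At level $j$ there are at least $(Z_j-1)/2$ adjacent pairs with signs $(-,+)$, and these pairs are disjoint. Let $y$ be the earliest point of $S$ that comes from such a pair. It comes from the second half of the first piece or from the first half of the second. Unless $y$ is the first point of $S$, its predecessor comes from outside the pair, and so from a parameter at distance at least $4^{-j-1}$. By Lemma \ref{l:koch}, the jump ending at $y$ has length at least $r_{j+1}/2-2\eta\ge r_{j+1}/4$.

Thus at least $(Z_j-3)/2$ jumps have length at least $r_{j+1}/4$. For each jump $e$, the sum of the $r_{j+1}$ that are at most $4|e|$ is $\lesssim|e|$. Therefore
\[
\E\cost_\prec(S)\gtrsim\sum_{j=1}^{N-1}r_{j+1}(\E Z_j-3).
\]
By Lemma \ref{l:signs} and $4^{-j}\le r_j\le3^{-j}$, the sum is at least $c'N/m-3$ for some $c'>0$. This is $\gtrsim\sqrt N$ for large $N$.
\end{proof}

\section{Skew orders}\label{s:skew}

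Let $\Omega\subset G$ be finite. After a dilation, we may assume $\diam\Omega\le1$. Fix $\Lambda\ge2$ and $\theta\in(0,1]$, and put
\[
\rho_j=\Lambda^{-j},\qquad\kappa=c_1\Lambda^{-s}/10,\qquad w_j=\kappa\theta\rho_j.
\]
We will define nested partitions $\cC_0,\cC_1,\dots$ of $\Omega$ into \emph{cells}, starting from $\cC_0=\{\Omega\}$. The construction uses, for each $j\ge0$,
\begin{itemize}
\item a unit vector $k_j\in\R^q$ and shifts $t_{j,0},\dots,t_{j,M}\in[0,1)$;
\item a \emph{rounding map} $x\mapsto x^{(j)}$ that sends each cell of $\cC_j$ into itself and moves points by at most $\epsilon_j$, where $\epsilon_j\le w_j$.
\end{itemize}

Suppose that $C\in\cC_j$ has diameter at most $\rho_j$. Let $g$ be its first point in a fixed enumeration of $\Omega$, and let $\psi_1,\dots,\psi_M$ be the coordinates of $\psi_{g,\rho_j}$. Put $\psi_0=0$ and define the 2-Lipschitz functions
\[
f_{C,l}(x)=\langle k_j,\pi(x)\rangle+\theta\psi_l(x),\qquad x\in C,\quad l=0,\dots,M.
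\]
The \emph{label} of $x\in C$ is the integer vector
\[
\Big(\big\lfloor f_{C,l}(x^{(j)})/w_j+t_{j,l}\big\rfloor\Big)_{l=0}^M.
\]
The \emph{children} of $C$ are the nonempty sets on which the label takes a given value, and we order them lexicographically by label. The children of all cells of $\cC_j$ form $\cC_{j+1}$.

\begin{lemma}\label{l:cells}
Let $C\in\cC_j$ and $x,y\in C$.
\begin{enumerate}[label=(\arabic*)]
\item If $x$ and $y$ lie in the same child, then $|\langle k_j,\pi(y)-\pi(x)\rangle|\le5w_j$ and $d(x,y)\le\rho_{j+1}$.
\item If the child containing $x$ precedes the child containing $y$, then
\begin{equation}\label{e:causal}
\langle k_j,\pi(y)-\pi(x)\rangle>-\theta d(x,y)-4\epsilon_j.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), we have $|f_{C,l}(x)-f_{C,l}(y)|\le w_j+4\epsilon_j\le5w_j$ for all $l$. Taking $l=0$ gives the first claim. Subtracting gives $|\psi_l(x)-\psi_l(y)|\le10\kappa\rho_j$, and then \eqref{e:chart} gives the second. In case (2), there is an $l$ with $f_{C,l}(x^{(j)})<f_{C,l}(y^{(j)})$. Hence $f_{C,l}(y)-f_{C,l}(x)>-4\epsilon_j$, and \eqref{e:causal} follows as $\psi_l$ is 1-Lipschitz.
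\end{proof}

By (1), the construction can be continued, and the cells eventually become single points. The orders on children then define a linear order of $\Omega$ in which every cell is an interval. We call it a \emph{skew order}. The \emph{level} of a jump is the largest $j$ such that both its endpoints lie in one cell of $\cC_j$. A jump of level $j$ satisfies \eqref{e:causal} and has length at most $\rho_j$. It starts at the last point of $S$ in a cell of $\cC_i$, for every $i>j$.

In the next two sections, $S\subset\Omega$ has between 2 and $n$ points, and $\Gamma$ is a curve of length $\ell=\opt(S)$ obtained by joining the points of $S$ by geodesics in an optimal order. We let $X_j$ be a maximal $\rho_j$-separated subset of $\Gamma$. The \emph{balls of level $j$} are the balls $B(z,10\rho_j)$ with $z\in X_j$, indexed by $j$ and $z$. For such a ball $B$, we write
\[
\rho_B=\rho_j,\qquad a_B=|\langle k_j,v_B\rangle|.
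\]
By Lemma \ref{l:dir}(1), the function $\langle k_j,\pi(\cdot)\rangle$ varies by $\lesssim(a_B+b_B)\rho_j$ on $S\cap B$. Thus $S\cap B$ can be cut into
\begin{equation}\label{e:slabs}
\lesssim1+(a_B+b_B)/\theta
\end{equation}
sets on each of which this function varies by at most $\theta\rho_j$. We call these sets \emph{slabs}.

\section{Random orders}\label{s:random}

We now prove the upper bound in Theorem \ref{th:random}. Take $\Lambda=2$, and let every rounding map be the identity, so that $\epsilon_j=0$. Let all $k_j$ be equal to one uniformly random unit vector $k$. Let the shifts be uniform on $[0,1)$, independent of each other and of $k$.

The shifts ensure that few cells meet a slab.

\begin{lemma}\label{l:count-random}
Let $B$ be a ball of level $j$. Conditionally on $k$, the expected number of cells of $\cC_j$ that meet $S\cap B$ is $\lesssim1+(a_B+b_B)/\theta$.
\end{lemma}

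\begin{proof}
By \eqref{e:slabs}, it suffices to bound the expected number of cells meeting one slab $Y$ by a constant. Let $i<j$, and condition also on the shifts of levels less than $i$. This determines $\cC_i$. For $C\in\cC_i$, each $f_{C,l}$ varies on $Y\cap C$ by at most $21\theta\rho_j=21\kappa^{-1}2^{i-j}w_i$. The $l$th entry of the label therefore takes at most $1+21\kappa^{-1}2^{i-j}$ values on $Y\cap C$ in expectation. The $M+1$ shifts are independent, so the expected number of children of $C$ that meet $Y$ is at most $(1+21\kappa^{-1}2^{i-j})^{M+1}$. The product of these numbers over $i<j$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:random}]
By \eqref{e:causal}, every jump satisfies $\langle k,\Delta_e\rangle>-\theta|e|$. Call $e$ \emph{steep} if $\langle k,\Delta_e\rangle\ge\theta|e|$, and \emph{shallow} otherwise. The sum of $\langle k,\Delta_e\rangle$ over all jumps telescopes, and so is at most $\diam S\le\ell$. Hence
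\[
\theta\sum_{e\text{ steep}}|e|\le\ell+\theta\sum_{e\text{ shallow}}|e|,
\]
which gives
\begin{equation}\label{e:shallow}
\cost_\prec(S)\le\frac\ell\theta+2\sum_{e\text{ shallow}}|e|.
\end{equation}

Jumps of length at most $\ell/n$ contribute at most $\ell$. Every other jump has $\rho_j<|e|\le2\rho_j$ for some $j\ge1$ with $\ell/(2n)<\rho_j<\ell$. There are $\lesssim\log n$ such values of $j$. Assign $e$ to a ball $B$ of level $j$ whose center is within $\rho_j$ of the starting point of $e$. Both endpoints lie in $B$.

Suppose that a shallow jump $e$ is assigned to $B$. Then $|\langle k,\Delta_e\rangle|<\theta|e|$. Lemma \ref{l:dir}(2) with $\tau=1/10$ shows that either $b_B>100^{-s}$ or $a_B\le2\theta+80b_B$. In both cases
\begin{equation}\label{e:event}
a_B\le C_0(\theta+b_B),
\end{equation}
with $C_0$ depending only on $s$. This event depends only on $k$. As $q\ge2$, it has probability $\lesssim\theta+b_B$.

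Since $|e|>\rho_j$, each jump assigned to $B$ starts at the last point of $S$ in a cell of $\cC_j$. By Lemma \ref{l:count-random}, for each $k$ satisfying \eqref{e:event}, the expected number of these jumps is $\lesssim1+b_B/\theta$. The expected total length of the shallow jumps assigned to $B$ is therefore
\[
\lesssim\rho_B(\theta+b_B)\left(1+\frac{b_B}\theta\right)\lesssim\theta\rho_B+\frac{b_B^2\rho_B}\theta.
\]
Summing over $B$ with Lemma \ref{l:li} and using \eqref{e:shallow}, we get
\[
\E\cost_\prec(S)\lesssim\left(\theta\log n+\theta^{-1}\right)\ell.
\]
Taking $\theta=(\log_2n)^{-1/2}$ gives the upper bound. The lower bound was proved in Section \ref{s:lower}.
\end{proof}

\section{Deterministic orders}\label{s:det}

We now prove the upper bound in Theorem \ref{th:det}. Randomness was used twice in the last section: to keep the boundaries of cells from accumulating, and to keep $k$ from being orthogonal to $\Gamma$. We replace the first use by rounding and the second by rotation.

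\subsection{Rounding and rotation}
Let $H$ be an integer larger than a constant depending on $G$, and put
\[
\Lambda=2^H,\qquad\theta=\Lambda^{-H/4},\qquad K=\Lambda^{s+1},\qquad p=\frac1{q-1}.
\]
We write $X\lessapprox Y$ if $X\le2^{CH}Y$ with $C$ depending only on $G$. Take all shifts to be zero, and let $k_j=k(j\theta)$, where
\[
k(t)=\left(\tbinom{q-1}{i}^{1/2}\cos^it\,\sin^{q-1-i}t\right)_{i=0}^{q-1}.
\]
These are unit vectors, and $|k_i-k_j|\lesssim|i-j|\theta$.

To define the rounding maps, choose an increasing sequence of maximal $\rho_j/2$-separated subsets of $\Omega$. Join each point of the $(j+1)$st set to a nearest point of the $j$th. The descendants of the points of the $j$th set form a partition $\cD_j$ of $\Omega$ into \emph{cubes}. These partitions are nested. Each cube of $\cD_j$ contains its center and lies within $\rho_j$ of it. By doubling, a ball of radius $10\rho_j$ meets $\lesssim1$ cubes of $\cD_j$.

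Let $x^{(j)}$ be the center of the cube of $\cD_{j+H}$ containing $x$. We can take $\epsilon_j=\rho_{j+H}=\theta^4\rho_j$, which is less than $w_j$ for large $H$. By induction, every cell of $\cC_{j+1}$ is a union of cubes of $\cD_{j+H}$. In particular, the rounding maps preserve cells, as required.

\begin{lemma}\label{l:count-det}
If $B$ is a ball of level $j$, then $S\cap B$ meets $\lessapprox1+(a_B+b_B)/\theta$ cells of $\cC_{j+1}$.
\end{lemma}

\begin{proof}
By \eqref{e:slabs}, it suffices to show that a slab $Y$ meets $\lessapprox1$ cells. Put $i_0=\max\{0,j-H+1\}$. The cells of $\cC_{i_0}$ are unions of cubes of $\cD_j$, so $Y$ meets $\lesssim1$ of them. Let $i_0\le i\le j$ and $C\in\cC_i$. As $|k_i-k_j|\lesssim H\theta$, each $f_{C,l}$ varies by $\lesssim H\theta\rho_j$ on $Y\cap C$. Rounding changes its values by at most $2w_i$. So the number of children of $C$ that meet $Y$ is
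\[
\lesssim(1+H\Lambda^{s+i-j})^{M+1}.
\]
This is $\lesssim1$ when $i<j-s$, and $\lessapprox1$ for the remaining $s+1$ values of $i$. There are at most $H$ values of $i$ in all, so the product is $\lessapprox1$.
\end{proof}

Let $j_0$ be the largest $j$ with $\rho_j\ge\diam S$. Put $N=\lceil\log_2n\rceil+1$ and $j_1=j_0+N$. Then
\[
\rho_{j_0+1}<\diam\Gamma,\qquad\rho_{j_0}\le\Lambda\ell,\qquad\rho_{j_1}\le\ell/n.
\]
From now on, all balls have level between $j_0$ and $j_1$. Lemma \ref{l:li} gives
\begin{equation}\label{e:sums}
\sum_{B\text{ of level }j}\rho_B\lessapprox\ell\quad\text{for each }j,\qquad\sum_Bb_B^2\rho_B\lesssim\ell.
\end{equation}
If $B$ has level $j$ and $B'\subset B$ has level $j+1$, then Lemma \ref{l:dir}(3) gives
\begin{equation}\label{e:drift}
\min_\pm|v_{B'}\pm v_B|\lesssim\Lambda^sb_B.
\end{equation}
We call $B$ \emph{bad} if $a_B\le K(\theta+b_B)$, and \emph{good} otherwise. Finally, put
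\[
W=\theta^pN+\theta^{2p-4}.
\]
As $p\le1$, we have $W\ge\theta N+\theta^{-2}$. Our goal is to show that $\cost_\prec(S)\lessapprox W\ell$.

\subsection{Bad balls}
The next proposition says that a curve cannot stay orthogonal to $k_j$ for many levels without bending.

\begin{proposition}\label{p:bad}
We have $\sum_{B\text{ bad}}\rho_B\lessapprox W\ell$.
\end{proposition}

\begin{proof}
Call $B$ \emph{parallel} if $a_B\le2K\theta$. A bad ball that is not parallel has $b_B>\theta$. By \eqref{e:sums}, such balls contribute $\lesssim\theta^{-2}\ell$, and the balls of level $j_0$ contribute $\lessapprox\ell$. It remains to treat the parallel balls of level greater than $j_0$.

Arrange the balls in a forest by joining each point of $X_{j+1}$ to a nearest point of $X_j$. Each ball is then contained in its parent. For a large constant $A$ depending on $G$, define
\[
\mu=\lceil(AK\theta)^p/\theta\rceil\lessapprox\theta^{p-1},\qquad
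h(B)=\theta+\mu\theta^{-2}b_B^2+\one_{\{B\text{ has level }j_1\}}.
\]
For a parallel ball $B$, let $\cR(B)$ consist of $B$ and those descendants $B'$ for which the chain from $B$ to $B'$, ends included, contains at most $(q-1)\mu+1$ parallel balls. Each ball belongs to at most $q\mu$ of these families.

Let $B=B_j,B_{j+1},\dots,B_{j_1}$ be a chain of descendants of a parallel ball $B$. We claim that
\begin{equation}\label{e:chain}
\sum_{i\,:\,B_i\in\cR(B)}h(B_i)\ge1.
\end{equation}
This is clear if $B_{j_1}\in\cR(B)$. Otherwise, the part of the chain in $\cR(B)$ contains $(q-1)\mu+1$ parallel balls. Taking every $\mu$th one, we get parallel balls at levels $j=i_1<\dots<i_q$ with $i_{l+1}-i_l\ge\mu$. Put $T=i_q-i_1$. If $T\ge1/\theta$, then the terms $\theta$ give \eqref{e:chain}. So assume $T<1/\theta$.

Put $\tau_l=i_l\theta$ and $P(t)=\langle k(t),v_B\rangle$. By \eqref{e:drift} and the definition of parallel balls,
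\begin{equation}\label{e:small}
|P(\tau_l)|\le2K\theta+K\sum_{i_1\le i<i_q}b_{B_i},\qquad l=1,\dots,q.
\end{equation}
The function $P$ is a homogeneous polynomial of degree $q-1$ in $\cos t$ and $\sin t$, and the $\tau_l$ are distinct points of an interval of length less than 1. Hence
\[
P(t)=\sum_{l=1}^qP(\tau_l)\prod_{l'\ne l}\frac{\sin(t-\tau_{l'})}{\sin(\tau_l-\tau_{l'})}.
\]
The coordinates of $k(t)$ are linearly independent functions, so $\max|P|\gtrsim1$. For each $l$, all the differences $|\tau_l-\tau_{l'}|$ are at least $\mu\theta$, and one of them is at least $T\theta/2$. It follows that
\[
\max_l|P(\tau_l)|\gtrsim(\mu\theta)^{q-2}T\theta=(\mu\theta)^{q-1}\frac T\mu\ge AK\theta\frac T\mu.
\]
Since $T\ge\mu$, for large $A$ this and \eqref{e:small} give $\sum b_{B_i}\ge\theta T/\mu$. The sum has $T$ terms, so Cauchy--Schwarz gives $\sum b_{B_i}^2\ge\theta^2T/\mu^2\ge\theta^2/\mu$. This proves \eqref{e:chain}.

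Now let $B$ be parallel, with level $j>j_0$ and center $z$. For each $t\in[0,\rho_j/4]$, connectedness gives a point $x_t\in\Gamma$ with $d(x_t,z)=t$. Take a point of $X_{j_1}$ nearest to $x_t$, together with its ancestors. The member of this chain at level $i$ is within $2\rho_i$ of $x_t$. As $X_j$ is $\rho_j$-separated and $\Lambda$ is large, the member at level $j$ is $z$. A given ball $B'$ can occur in the chain of $x_t$ only for $t$ in an interval $I_{B'}$ of length $4\rho_{B'}$. Thus \eqref{e:chain} gives $\sum_{B'\in\cR(B)}h(B')\one_{I_{B'}}\ge1$ on $[0,\rho_j/4]$. Integrating, we get
\[
\rho_B\le16\sum_{B'\in\cR(B)}h(B')\rho_{B'}.
\]
Summing over $B$ and using \eqref{e:sums}, the parallel balls contribute
\[
\lesssim\mu\sum_{B'}h(B')\rho_{B'}\lessapprox\mu(\theta N+\mu\theta^{-2})\ell\lessapprox W\ell.\qedhere
\]
\end{proof}

Write $\one_B=1$ if $B$ is bad and $\one_B=0$ otherwise. We have $b_B\le\theta+b_B^2/\theta$ and $\one_Bb_B/\theta\le\one_B+b_B^2/\theta^2$. So Proposition \ref{p:bad} and \eqref{e:sums} give
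\begin{equation}\label{e:budget}
\sum_B\rho_B\left(1+\frac{b_B}\theta\right)(b_B+\one_B)\lessapprox W\ell.
\end{equation}

\subsection{Telescoping}
In Section \ref{s:random} we summed the jumps against the fixed vector $k$. Here we use vectors that follow the curve. For a ball $B$ of level $j$, let $\xi_B\in\{v_B,-v_B\}$ satisfy $\langle k_j,\xi_B\rangle=a_B$. Suppose that $B'\subset B$ has level $j+1$. If $B$ is good, then $a_B$ is much larger than both $|k_{j+1}-k_j|$ and the left side of \eqref{e:drift}. The one of $\pm v_{B'}$ that is closer to $\xi_B$ then has positive inner product with $k_{j+1}$, and so it is $\xi_{B'}$. In all cases we get
\begin{equation}\label{e:xi}
|\xi_{B'}-\xi_B|\lesssim\Lambda^sb_B+\one_B.
\end{equation}

We now consider only cells that meet $S$. For such a cell $C\in\cC_j$ with $j_0\le j\le j_1$, choose a ball $B(C)$ of level $j$ whose center is within $\rho_j$ of a point of $S\cap C$. Then $S\cap C\subset B(C)$, and $B(C')\subset B(C)$ whenever $C'$ is a child of $C$. Write $\xi_C=\xi_{B(C)}$. Let $\cJ$ be the set of jumps whose level $j$ satisfies $j_0\le j<j_1$. For such a jump $e$, let $C_e$ be the cell of $\cC_j$ containing both endpoints.

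\begin{lemma}\label{l:telescope}
We have $\sum_{e\notin\cJ}|e|\lessapprox W\ell$ and $\sum_{e\in\cJ}\langle\xi_{C_e},\Delta_e\rangle\lessapprox W\ell$.
\end{lemma}

\begin{proof}
The set $S$ lies in one ball of level $j_0$, so by Lemma \ref{l:count-det} it meets $\lessapprox1/\theta$ cells of $\cC_{j_0}$. The jumps of level less than $j_0$ thus contribute $\lessapprox\ell/\theta$. Those of level at least $j_1$ contribute at most $n\rho_{j_1}\le\ell$. This proves the first bound.

For a cell $C$, let $D(C)=\pi(y)-\pi(x)$, where $x$ and $y$ are the first and last points of $S\cap C$. For $C\in\cC_j$ with $j_0\le j<j_1$, we have
\[
\sum_{e\in\cJ\,:\,C_e=C}\Delta_e=D(C)-\sum_{C'\text{ child of }C}D(C').
\]
Here, and in the sums below, a cell is regarded together with its level. Taking inner products with $\xi_C$ and summing gives
\[
\sum_{e\in\cJ}\langle\xi_{C_e},\Delta_e\rangle=\sum_{C\in\cC_{j_0}}\langle\xi_C,D(C)\rangle-\sum_{C\in\cC_{j_1}}\langle\xi_C,D(C)\rangle+\sum_{j=j_0}^{j_1-1}\sum_{C\in\cC_j}\ \sum_{C'\text{ child of }C}\langle\xi_{C'}-\xi_C,D(C')\rangle.
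\]
As before, the first two sums are $\lessapprox\ell/\theta$ in absolute value.

For the third sum, fix a ball $B$ of level $j$, and let $C'$ be a child of a cell $C\in\cC_j$ with $B(C)=B$. By Lemma \ref{l:dir}(1), $D(C')=tv_B+w$ with $|t|\lesssim\rho_B$ and $|w|\lesssim b_B\rho_B$. By Lemma \ref{l:cells}(1), $|\langle k_j,D(C')\rangle|\lesssim\theta\rho_B$. Hence $a_B|t|\lesssim(\theta+b_B)\rho_B$, and so
\[
|D(C')|\lesssim\frac{\theta+b_B}{\theta+a_B+b_B}\,\rho_B.
\]
By Lemma \ref{l:count-det}, there are $\lessapprox(\theta+a_B+b_B)/\theta$ such cells $C'$. The sum of $|D(C')|$ over them is thus $\lessapprox(1+b_B/\theta)\rho_B$. The second bound now follows from \eqref{e:xi} and \eqref{e:budget}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:det}]
We divide $\cJ$ into three classes. A jump $e\in\cJ$ of level $j$ is \emph{short} if $|e|\le\theta^2\rho_j$ or $|e|\le\rho_{j_1}$. By Lemma \ref{l:count-det} and \eqref{e:sums}, there are $\lessapprox\ell/(\theta\rho_j)$ jumps of level $j$. So the short jumps have total length $\lessapprox(\theta N+1)\ell$.

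Let $e=(x,y)\in\cJ$ have level $j$ and not be short. Define $m$ by $\rho_{m+1}<|e|\le\rho_m$. Then $j\le m<j_1$ and $m-j<H/2$. Put $B_j=B(C_e)$. For $j<i\le m$, choose a ball $B_i$ of level $i$ whose center is within $\rho_i$ of $x$. These balls are nested and contain both $x$ and $y$. Call $e$ \emph{irregular} if one of them is bad, and \emph{regular} otherwise.

Charge each irregular jump to one of its bad balls $B=B_i$. We have $|e|\le\rho_B$, and $x$ is the last point of $S$ in a cell of $\cC_{i+1}$. By Lemma \ref{l:count-det} and the definition of bad balls, $\lessapprox1+b_B/\theta$ jumps are charged to $B$. By \eqref{e:budget}, the irregular jumps have total length $\lessapprox W\ell$.

Now let $e$ be regular. We claim that
\begin{equation}\label{e:forward}
\langle\xi_{C_e},\Delta_e\rangle\ge|e|/4.
\end{equation}
Good balls have $b_B<1/K$. Thus \eqref{e:xi} gives $|\xi_{C_e}-\xi_{B_m}|\lesssim H/\Lambda$, which makes this distance at most $1/10$ for large $H$. Apply Lemma \ref{l:dir}(2) in $B_m$ with $\tau=1/(10\Lambda)$. It shows that $|\Delta_e|\ge|e|/2$, and that $u=\Delta_e/|\Delta_e|$ is within $80\Lambda b_{B_m}\le1/10$ of $\xi_{B_m}$ or of $-\xi_{B_m}$. In the second case, since $B_m$ is good and $|k_j-k_m|\lesssim H\theta$,
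\[
\langle k_j,u\rangle\le-K(\theta+b_{B_m})+80\Lambda b_{B_m}+|k_j-k_m|\le-4\theta.
\]
This gives $\langle k_j,\Delta_e\rangle\le-2\theta|e|$. But $4\epsilon_j=4\theta^4\rho_j\le\theta|e|$ as $e$ is not short, so this contradicts \eqref{e:causal}. Hence $u$ is within $1/5$ of $\xi_{C_e}$, and \eqref{e:forward} follows.

By \eqref{e:forward} and Lemma \ref{l:telescope},
\[
\frac14\sum_{e\text{ regular}}|e|\le\sum_{e\in\cJ}\langle\xi_{C_e},\Delta_e\rangle+\sum_{e\text{ short or irregular}}|e|\lessapprox W\ell.
\]
Altogether, $\cost_\prec(S)\lessapprox(\theta^pN+\theta^{2p-4})\opt(S)$.

Finally, let $H$ be the least sufficiently large integer for which $\theta=2^{-H^2/4}\le N^{-1/(4-p)}$. Then $H\lesssim\sqrt{\log N}$ and $N^{-1/(4-p)}\lessapprox\theta$. Both $\theta^pN$ and $\theta^{2p-4}$ are then
\[
\lessapprox N^{1-\frac p{4-p}}=N^{1-\frac1{4q-5}}.
\]
The order depends only on $\Omega$ and $n$, and $N\lesssim\log n$. This proves the upper bound. The lower bound was proved in Section \ref{s:lower}.
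\end{proof}

\end{document}
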